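# Viscous shocks of the stochastic Burgers equation with smooth noise: global stability and sharp fluctuation exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dunlap and Ryzhik constructed stationary viscous shocks for the Burgers equation forced by noise that is smooth in space and white in time. They proved stability, without a rate, for data trapped between two shock profiles, and left open the size of the shock's fluctuations. We prove stability under arbitrary $L^1$ perturbations, with an explicit rate. For compactly supported unimodal noise covariance, we show that the shock position has variance of order $t$ in the stationary state and of order $t^{2/3}$ when started between two constants. The proof establishes the KPZ exponents $1/3$ and $2/3$ for this model, at every fixed noise strength, without exact formulas or an explicit invariant measure.

## 1. Introduction

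### 1.1 Setting

Consider
$$du=\tfrac12[\partial_x^2u-\partial_x(u^2)]\,dt+d(\partial_xV),\qquad V=\rho*W.\tag{1.1}$$
Here $dW$ is space-time white noise and $\rho\in C^\infty\cap H^1(\mathbb R)$ is even and nonzero. Put $R=\rho*\rho$. Let $\mathcal X$ be the space of continuous functions that are $O(|x|^\ell)$ at infinity for every $\ell>1/2$. All solutions are driven by the same noise, and their initial data are jointly independent of it.

We use the following results of Dunlap, Graham and Ryzhik [DGR, Theorems 1.1–1.3, Propositions 3.1–3.2].

* Equation (1.1) is well posed in $\mathcal X$. It preserves order and contracts $L^1$ distances.
* Solutions started from constants $a_1<\dots<a_k$ converge jointly in law in $\mathcal X^k$ to a measure $\nu_{a_1,\dots,a_k}$, invariant under the dynamics and under translations. Under this measure the components are ordered and have spatial averages $a_i$. Adding a constant to every $a_i$ adds it to every component.

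Fix $a_B<a_T$ and put
$$a=\tfrac12(a_T-a_B),\qquad \bar a=\tfrac12(a_T+a_B).$$
The *background* is a pair of solutions $u_B<u_T$ with one of two initial conditions:

* **(F)** flat: $(u_B,u_T)(0,\cdot)=(a_B,a_T)$;
* **(S)** stationary: $(u_B,u_T)(0,\cdot)\sim\hat\nu$, where $d\hat\nu=\frac{(v_T-v_B)(0)}{2a}\,d\nu_{a_B,a_T}(v_B,v_T)$.

The shock position solves
$$\dot b_t=\tfrac12\big(u_B+u_T-\partial_x\log(u_T-u_B)\big)(t,b_t),\qquad b_0=0.$$
For $\gamma\in\mathbb R$, the shock profile is
$$S_\gamma(t,x)=\frac{u_B(t,x)}{1+e^{\gamma-Y_t(x)}}+\frac{u_T(t,x)}{1+e^{Y_t(x)-\gamma}},\qquad Y_t(x)=\int_{b_t}^x(u_T-u_B)(t,y)\,dy .$$
It solves (1.1) [DR, Section 3].

### 1.2 Previous results

Dunlap and Ryzhik [DR, Theorem 1.1] proved that in case (S) the triple $(u_B,u_T,S_\gamma)$ is stationary as seen from $b_t$. Their Theorem 1.2 concerns case (F). It shows that a solution starting between two profiles $S_{\gamma_1}$ and $S_{\gamma_2}$ converges to a profile in $L^1$ almost surely, and to the stationary shock in law. It gives no rate. They leave the estimation of $b_t$ open. Without noise, stability under all $L^1$ perturbations is due to Freistühler and Serre [FS].

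For *space-time white* noise, Dunlap and Sorensen [DS] found the limit laws of $b_t$. The limit is Gaussian on scale $t^{1/2}$ in case (S), and a difference of Tracy–Widom GOE variables on scale $t^{1/3}$ in case (F). They use the explicit jointly invariant measures and convergence to the KPZ fixed point. The KPZ exponents for white noise were proved in [BQS] using the Brownian invariant measure.

These tools are not available for (1.1). The large-scale spatial correlations of $\nu_0$ are stated as an open question in [DGR]. For the associated polymer, the best bounds I know place the wandering exponent between $3/5$ and $3/4$ [BTV, La, Me]. Gaussian concentration bounds the free-energy exponent by $1/2$ [RT].

### 1.3 New results

**Theorem A (global stability, with a rate).** *Take background (F) or (S). Let $u$ solve (1.1) with $u(0,\cdot)\in\mathcal X$ and*
$$\int_{-\infty}^0|u-u_T|(0,y)\,dy+\int_0^\infty|u-u_B|(0,y)\,dy<\infty.$$
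*Put $\gamma=\int_{-\infty}^0(u-u_T)(0,y)\,dy+\int_0^\infty(u-u_B)(0,y)\,dy$ and $w_t=(u-S_\gamma)(t,\cdot)$. For each $\delta>0$ there is an almost surely finite $C_\delta$, not depending on $u$, such that almost surely, for all $t\ge0$,*
$$\|w_t\|_{L^1}\le C_\delta\, e^{2|\gamma|+\|w_0\|_{L^1}}\int|w_0(y)|\min\big\{1,\ e^{(a+\delta)|y|-(a^2/2-\delta)t}\big\}\,dy.\tag{1.2}$$
*In particular, $\|w_t\|_{L^1}\to0$ almost surely. If $w_0(y)=O(e^{-a|y|})$, then*
$$\limsup_{t\to\infty}t^{-1}\log\|w_t\|_{L^1}\le-\tfrac18(a_T-a_B)^2 .\tag{1.3}$$
*In case (F), equality holds in (1.3) for some data in this class.*

The data in [DR, Theorem 1.2] satisfy $w_0=O(e^{-2a|y|})$, so (1.3) applies to them. Theorem A does not even require $u_B\le u\le u_T$. For deterministic data in case (F), combining it with [DR, Propositions 3.4 and 4.3] gives convergence in law to the stationary shock, seen from $b_t$, in $\mathcal X^2\times L^1_{\rm loc}$.

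The next two theorems assume that $\rho$ has compact support. Their lower bounds also assume

**(U)** $R$ is nonincreasing on $[0,\infty)$.

Condition (U) holds whenever $\rho\ge0$ is nonincreasing on $[0,\infty)$, because $R'(x)=\int_0^\infty\rho'(y)[\rho(x-y)-\rho(x+y)]\,dy$. It thus covers the standard mollifier with any amplitude and width. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

**Theorem B (shock position).** *Let $\rho\in C_c^\infty$. Put $\alpha=1/3$ in case (F) and $\alpha=1/2$ in case (S). Then $\mathbb Eb_t=\bar at$, and*
$$\|b_t-\bar at\|_p\le C_p\,t^{\alpha}\qquad(t\ge1,\ 1\le p<\infty).$$
*Under (U), $\operatorname{Var}b_t\ge c\,t^{2\alpha}$ for all large $t$.*

Under (U), the Paley–Zygmund inequality then gives $\inf_z\mathbb P(|b_t-z|\ge ct^\alpha)\ge c$ for large $t$. So the shock position is not tight in any deterministic frame.

**Theorem C (KPZ exponents).** *Let $\rho\in C_c^\infty$. Let $h$ solve*
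$$dh=\tfrac12[\partial_x^2h-(\partial_xh)^2+R(0)]\,dt+dV,\qquad h(0,\cdot)=0.$$
*Let $v\sim\nu_0$. Let $X$ be the point-to-line polymer of length $t$ started at $0$, under its annealed law (Section 2). For $t\ge1$, $x\ge0$ and $1\le p<\infty$,*
$$\Big\|\int_0^xv\Big\|_p\le C_px^{1/2},\qquad\|h(t,0)-\mathbb Eh(t,0)\|_p\le C_pt^{1/3},\qquad\sup_{s\le t}\|X_s\|_p\le C_pt^{2/3}.$$
*Under (U), all three have matching lower bounds for $p=2$ and large $x$, $t$.*

Theorems B and C identify orders of magnitude. I do not prove limit laws.

### 1.4 Method

Gaussian integration by parts expresses covariances of $h$ through two polymers. Exchanging the two paths cancels every contribution after their first meeting. These two steps follow Gu and Quastel [GQ], who used integration by parts for white noise, and Rassoul-Agha, Shen, Zhang and Zheng [RSZZ], who combined it with path exchange for the O'Connell–Yor polymer. See also [GQX].

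In those solvable models, what remains is exactly a meeting probability. For smooth noise, it is a weighted time that the paths spend close together *before* meeting. The main new ingredient is Section 4, which bounds this time uniformly in $t$.

## 2. Polymers

If $u$ solves (1.1), then $u(t,x+\bar at)-\bar a$ solves it with a sheared noise of the same law. The shock position becomes $b_t-\bar at$. We therefore assume from now on that
$$a_B=-a,\qquad a_T=a.$$
Constants $c,C>0$ may depend on $\rho$, $a$ and moment exponents, but not on times or starting points.

Fix $t>0$. For a continuous path $X$ and an interval $I\subset[0,t]$, set
$$H_I(X)=-\iint\mathbf 1_I(t-r)\,\rho(X_{t-r}-y)\,W(dr,dy),\qquad H=H_{[0,t]}.$$
This is a centered Gaussian field with covariance $\int_IR(X_s-X'_s)\,ds$. Let $E_x$ denote expectation for Brownian motion started at $x$. For continuous $f$ of subquadratic growth, independent of $W$, define
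$$Z^f(t,x)=E_x\,e^{H(X)+f(X_t)},\qquad L^f=\log Z^f,\qquad Q^f_x[F]=\frac{E_x[F(X)\,e^{H(X)+f(X_t)}]}{Z^f(t,x)}.$$
By the Cole–Hopf transform and the Feynman–Kac formula [BC, DGR], $-\partial_xL^f$ solves (1.1) with initial condition $-f'$ whenever $f'\in\mathcal X$.

For $f(y)=\theta y$ we write $Z_\theta,L_\theta,Q_x^\theta$, and we omit $\theta$ when it is zero. Thus $h=R(0)t/2-L$. We often suppress the argument $t$. Annealed laws $\mathbb EQ$ are denoted by $\mathbf P$, with expectation $\mathbf E$.

Put $f_B(y)=-\int_0^yu_B(0,\cdot)$, and define $f_T$ likewise. By [DR, Lemmas 2.2 and 3.1],
$$Y_t=L^{f_B}(t,\cdot)-L^{f_T}(t,\cdot),\tag{2.1}$$
and $Y_t$ is an increasing bijection of $\mathbb R$ whose zero is $b_t$.

**Shear.** For a deterministic continuous path $\eta$, the field $\tilde H=H(\cdot+\eta)$ has the law of $H$. A tilde marks objects built from $\tilde H$. The Cameron–Martin formula with $\eta_s=\theta s$ gives
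$$L^{f+\theta\,\cdot}(t,x)=\theta x+\tfrac12\theta^2t+\tilde L^{f(\cdot+\theta t)}(t,x).\tag{2.2}$$
It also shows that $X_s-x-\theta s$ under $\mathbf P_x^\theta$ has the law of $X_s$ under $\mathbf P_0$. Taking instead $\eta_r=\theta\min(r,s)$ gives
$$\log Q_0[e^{\theta X_s}]=\tfrac12\theta^2s+\tilde L(t,0)-L(t,0),\qquad s\le t.\tag{2.3}$$

**Path exchange.** For paths $X,X'$ started at $x>x'$, let $D=X-X'$. Let $\tau$ be the first zero of $D$, with $\tau=\infty$ if there is none.

**Lemma 2.1.**

1. *Under $Q=Q^f_x\otimes Q^f_{x'}$, we have $Q(\tau\le s)=2Q(D_s<0)$. For odd $F$ with $F(D_s)$ integrable, $Q[F(D_s)]=Q[F(D_s);\tau>s]$.*
2. *For terminal functions $f,g$ and $z\in\mathbb R$,*
$$Q^f_x(X_t<z)\,Q^g_{x'}(X_t>z)\le\frac{Z^f(x')Z^g(x)}{Z^f(x)Z^g(x')}.$$
3. *Let $A$ be a bounded interval and $\beta(x)=Q^f_x(X_t\in A)$. If $x_1<x_2<x_3$, then $\beta(x_2)\ge\min\{\beta(x_1),\beta(x_3)\}$.*

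*Proof.* Exchanging the paths after $\tau$ preserves product Wiener measure, by the strong Markov property. It preserves each unordered pair $\{X_s,X_s'\}$, and hence $H(X)+H(X')$. This proves (1). In (2) the two paths must meet, and the exchange gives the inequality.

For (3), let $A_1<A_2=A<A_3$ be intervals partitioning $\mathbb R$, and put $P_{ij}=Q^f_{x_i}(X_t\in A_j)$. The Karlin–McGregor exchange argument [KM] applies, since exchanges preserve the total weight. It identifies each minor of $P$ with the probability that the corresponding paths do not meet and end in the corresponding intervals. So all minors are positive, and the first row of $P^{-1}$ has signs $(+,-,+)$.

Suppose $\beta(x_2)<\kappa<\min\{\beta(x_1),\beta(x_3)\}$. Then $P(-\kappa,1-\kappa,-\kappa)^{\mathsf T}$ has signs $(+,-,+)$. Applying the first row of $P^{-1}$ gives $-\kappa>0$, a contradiction. ∎

## 3. Proof of Theorem A

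Introduce a middle solution $u_M$ with $u_B<u_M<u_T$. In case (F), start it from $0$. In case (S), since $\hat\nu\ll\nu_{-a,a}$, it suffices to work under $\nu_{-a,a}$, and we sample the triple from $\nu_{-a,0,a}$.

Put $f_M(y)=-\int_0^yu_M(0,\cdot)$. The functions $f_B,f_M,f_T$ have asymptotic slopes $a,0,-a$. Write $Z_B,Z_M,Z_T$ for their partition functions.

**Step 1: growth rates.** As a function of the noise, $L(t,0)$ is $\sqrt{R(0)t}$-Lipschitz. Gaussian concentration, (2.2) and Borel–Cantelli give, for each $\theta$,
$$L_\theta(t,0)-L(t,0)=\tfrac12\theta^2t+o(t)\quad\text{almost surely along integers }t.$$
If $|f(y)-\theta y|\le\Gamma+\epsilon|y|$, then, using Jensen's inequality for the lower bound,
$$|L^f-L_\theta|(t,0)\le\Gamma+\log Q_0^\theta[e^{\epsilon|X_t|}]\le\Gamma+\log\frac{Z_{\theta+\epsilon}+Z_{\theta-\epsilon}}{Z_\theta}(t,0).$$
The right side is $(|\theta|\epsilon+\epsilon^2/2)t+o(t)$. Letting $\epsilon\downarrow0$ through rationals, we get, along integers,
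$$\varepsilon_t:=\frac{Z_M(t,0)}{\min\{Z_B(t,0),Z_T(t,0)\}}=e^{-a^2t/2+o(t)}.\tag{3.1}$$

**Step 2: reduction to endpoint probabilities.** Put $f=\log(e^{f_B}+e^{\gamma+f_T})$. By (2.1), $S_\gamma=-\partial_xL^f$. The choice of $\gamma$ gives $w_0\in L^1$ and $\int w_0=0$ [DR, Lemma 5.2]. Set
$$m(y)=\exp\Big(-\int_{-\infty}^yw_0\Big),\qquad \bar m(x)=Q^f_x[m(X_t)].$$
Then $m(\pm\infty)=1$, $|\log m|\le\frac12\|w_0\|_{L^1}$, and $w_t=-\partial_x\log\bar m$.

Let $\beta_y(x)$ be the $Q_x^f$-probability that $X_t$ lies between $0$ and $y$. Since $\int m'=0$,
$$\bar m(x)=1-\int m'(y)\operatorname{sgn}(y)\,\beta_y(x)\,dy.$$
By Lemma 2.1(3), $\beta_y$ is unimodal on the rationals. Its variation there is therefore at most $2\sup_x\beta_y(x)$. As $\bar m$ is continuous,
$$\|w_t\|_{L^1}\le2e^{\|w_0\|_{L^1}}\int|w_0(y)|\sup_x\beta_y(x)\,dy.\tag{3.2}$$

**Step 3: a bound uniform in $x$.** By definition,
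$$\beta_y(x)\le\sup_{|z|\le|y|}e^{(f-f_M)(z)}\cdot\frac{Z_M}{Z_B+e^\gamma Z_T}(t,x).$$
By the asymptotic slopes, the first factor is at most $C_\delta e^{|\gamma|+(a+\delta)|y|}$.

Since $u_B<u_M<u_T$, the ratio $Z_B/Z_M$ increases in $x$ and $Z_T/Z_M$ decreases. Use the first fact for $x\ge0$ and the second for $x\le0$. This bounds the second factor by $e^{|\gamma|}\varepsilon_t$.

Together with $\beta_y\le1$, (3.1) and (3.2), this proves (1.2) at integer times. The $L^1$ contraction extends it to all times. Dominated convergence gives $\|w_t\|_{L^1}\to0$.

If $w_0=O(e^{-a|y|})$, the integral in (1.2) is $O\big(\exp\{-\frac a{a+\delta}(\frac{a^2}2-\delta)t\}\big)$. Letting $\delta\downarrow0$ gives (1.3).

**Step 4: sharpness.** In case (F), take $u(0,y)=-\partial_y\log(e^{ay}+1+e^{-ay})$. Then $\gamma=0$, $w_0=O(e^{-a|y|})$, and $\bar m=1+Z_M/(Z_B+Z_T)$. Since $L_a(x)-L(x)-ax$ is stationary in $x$, we have $\inf\bar m=1$. By Step 1,
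$$\|w_t\|_{L^1}\ge\log\bar m(0)=e^{-a^2t/2+o(t)}$$
along integers. ∎

## 4. The time two polymers spend close before meeting

From now on $\rho\in C_c^\infty$ and $\operatorname{supp}R\subset[-\ell_0,\ell_0]$. Let $G_r$ be the centered Gaussian density of variance $r$.

The first lemma involves no noise. It is essential that its constants do not depend on the weight $\varphi$.

**Lemma 4.1.** *Let $X,X'$ be independent Brownian motions on $[0,4]$ with $D_0=d>0$. Let $P$ be their law reweighted by $\varphi(X_4)\varphi(X_4')$, where $\varphi>0$ and the normalizing constant $\mathcal Z$ is finite. Then:*

1. *$P(\tau>1,\ D_1\le\ell)\le16\,\ell^2e^{\ell^2/2}\,P(3<\tau\le4)$ for every $\ell>0$.*
2. *$P(1<\tau\le2)\le16\,e^{-d^2/24}\,P(3<\tau\le4)$.*
3. *If $d\le d_0$, then $P\big[\int_0^{\tau\wedge2}|R'(D_s)|\,ds\big]\ge c(d_0)\,P(1<\tau\le2)$, with $c(d_0)>0$.*

*Proof.* Translate so that the starting points are $\pm d/2$. Put
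$$\varphi_r=G_{4-r}*\varphi,\qquad F_r(y)=G_r(y)\varphi_r(y),\qquad J(r)=r\|F_r\|_{L^2}^2/\mathcal Z.$$
For $r<r'$ we have $F_r(y)=\int k(y,z)F_{r'}(z)\,dz$, with the Brownian bridge kernel
$$k(y,z)=G_{r(r'-r)/r'}(y-rz/r').$$
Since $\int k\,dy=1$ and $\int k\,dz=r'/r$, Schur's test gives $\|F_r\|_{L^2}^2\le(r'/r)\|F_{r'}\|_{L^2}^2$. Thus $J$ is nondecreasing.

Before reweighting, $D$ and $X+X'$ are independent Brownian motions. Hence $(\tau,X_\tau)$ has density $(d/r)e^{-d^2/4r}G_r(z)^2$ at $(r,z)$. The conditional weight after such a meeting is $\varphi_r(z)^2$. So the density of $\tau$ under $P$ is
$$\pi(r)=d\,r^{-2}e^{-d^2/4r}J(r),\qquad0<r<4.\tag{4.1}$$

(1) By reflection, the unweighted density of $(X_1,X_1')$ on $\{\tau>1\}$ is
$$G_1(y)G_1(y')\,e^{-d^2/4+d(y-y')/2}\,\big(1-e^{-d(y-y')}\big),\qquad y>y'.$$
By Cauchy–Schwarz, $\iint_{0<y-y'\le\ell}F_1(y)F_1(y')\,dy\,dy'\le\ell\|F_1\|_{L^2}^2$. Therefore, for $r\in(3,4)$,
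$$P(\tau>1,\ D_1\le\ell)\le d\,\ell^2e^{-d^2/4+d\ell/2}J(1)\le16\,\ell^2e^{-d^2/6+d\ell/2}\,\pi(r).$$
The last exponent is at most $\ell^2/2$. Integrate over $r\in(3,4)$.

(2) For $r\in(1,2)$ and $r'\in(3,4)$, (4.1) and the monotonicity of $J$ give $\pi(r)\le16e^{-d^2/8+d^2/12}\pi(r')$. Integrate in both variables.

(3) The weight $\varphi_\tau(X_\tau)^2$ depends only on $\tau$ and $X+X'$. So, given $\tau=r$, the reweighting does not change the law of $D$ on $[0,r]$. Under that law, $D/\sqrt2$ is the norm of a three-dimensional Brownian bridge from $(d/\sqrt2,0,0)$ to the origin. The conditional mean of $\int_0^r|R'(D_s)|\,ds$ is therefore positive and continuous in $(d,r)\in[0,d_0]\times[1,2]$. Let $c(d_0)$ be its minimum. ∎

Now fix $x>x'$ and let $Q=Q_x\otimes Q_{x'}$. For $I=[s,s+4]\subset[0,t]$, let $Q^I$ be the same measure with $H$ replaced by $H-H_I$. Let $\mathcal G_I$ be generated by the noise at times $r$ with $t-r\notin I$. Then $Q^I$ is $\mathcal G_I$-measurable.

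Under $Q^I$, given the paths up to time $s$, their continuation on $I$ has the form in Lemma 4.1, with $\varphi=Z(t-s-4,\cdot)$. The next lemma restores the noise on $I$ at bounded cost.

**Lemma 4.2.** *Let $F\ge0$ be a bounded deterministic functional of the two paths, not almost everywhere zero. For every real $p$,*
$$\mathbb E\big[(Q[F]/Q^I[F])^p\,\big|\,\mathcal G_I\big]\le C_p,$$
*where $C_p$ depends only on $p$ and $R(0)$. In particular,*
$$c\,Q^I[F]\le\mathbb E\big[Q[F]\,\big|\,\mathcal G_I\big]\le C\,Q^I[F].\tag{4.2}$$

*Proof.* Let $\mathcal H=H_I(X)+H_I(X')$. For fixed paths, this is independent of $\mathcal G_I$ and is centered Gaussian with variance at most $16R(0)$. For any $\mathcal G_I$-measurable probability measure $\mu$ on pairs of paths and any $|q|\ge1$, Jensen's inequality gives
$$\mathbb E\big[\mu[e^{\mathcal H}]^q\,\big|\,\mathcal G_I\big]\le e^{8q^2R(0)}.$$
The ratio in the lemma equals $\mu[e^{\mathcal H}]/Q^I[e^{\mathcal H}]$, with $d\mu=F\,dQ^I/Q^I[F]$. Cauchy–Schwarz proves the moment bound. The cases $p=\pm1$ and Jensen's inequality give (4.2). ∎

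Define the quenched occupation time
$$A_\ell=\int_0^tQ(\tau>s,\ D_s\le\ell)\,ds.$$

**Proposition 4.3.** *For every integer $n\ge1$ and every $\ell>0$, uniformly in $t$ and $x>x'$,*
$$\mathbb EA_\ell^n\le C_{n,\ell}\,\sup_{s\le t}\mathbf P(D_s\le\ell)\le C_{n,\ell}.$$

*Proof.* The times outside $[1,t-3]$ have total length at most $4$. Their contribution has $n$th moment at most $4^n\sup_s\mathbf P(D_s\le\ell)$.

For $0\le s\le t-4$, put
$$k_s=Q(\tau>s+1,\ D_{s+1}\le\ell),\qquad q_s=Q(s+3<\tau\le s+4).$$
Let $k_s^I,q_s^I$ be the same probabilities under $Q^I$, with $I=[s,s+4]$. Condition on the paths up to time $s$ and apply Lemma 4.1(1) on $\{\tau>s\}$. This gives $k_s^I\le Cq_s^I$, so
$$\frac{k_s^n}{q_s^{n-1}}\le C\Big(\frac{k_s}{k_s^I}\Big)^n\Big(\frac{q_s^I}{q_s}\Big)^{n-1}q_s^I.$$
By conditional Cauchy–Schwarz and Lemma 4.2, the expectation is at most $C\,\mathbb Eq_s^I\le C\,\mathbb Eq_s$.

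The first meeting happens only once, so $\int_0^{t-4}q_s\,ds\le Q(\tau\le t)\le1$. Hölder's inequality now gives
$$\mathbb E\Big(\int_0^{t-4}k_s\,ds\Big)^n\le\mathbb E\int_0^{t-4}\frac{k_s^n}{q_s^{n-1}}\,ds\le C\,\mathbf P(\tau\le t).$$
Finally, $\mathbf P(\tau\le t)=2\mathbf P(D_t<0)$ by Lemma 2.1(1). ∎

## 5. Upper bounds in Theorem C

### 5.1 Integration by parts

Define
$$K_{\theta,\theta'}(x,x')=Q_x^\theta\otimes Q_{x'}^{\theta'}\Big[\int_0^tR'(X_s-X_s')\,ds\Big],\qquad K=K_{0,0}.$$

**Lemma 5.1.** *If $\Phi$ is a polynomial in $L_{\theta_1}(x_1),\dots,L_{\theta_k}(x_k)$, then*
$$\mathbb E\big[(\partial_xL_\theta(x)-\theta)\,\Phi\big]=\sum_j\mathbb E\big[\partial_j\Phi\;K_{\theta,\theta_j}(x,x_j)\big].$$

*Proof.* Let $\dot H$ be defined like $H$, with $\rho'$ in place of $\rho$. Differentiating under a translation of the whole path gives
$$\partial_xL_\theta(x)-\theta=E_x\big[\dot H(X)\,e^{H(X)+\theta X_t}\,e^{-L_\theta(x)}\big].$$
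Also, $\operatorname{Cov}(\dot H(X),H(X'))=\int_0^tR'(X_s-X_s')\,ds$. Multiply by $\Phi$ and, for fixed $X$, apply Gaussian integration by parts to $\dot H(X)$. There are three contributions.

* Differentiating $e^{H(X)}$ gives the factor $tR'(0)=0$.
* Differentiating $e^{-L_\theta(x)}$ gives $-\mathbb E[\Phi K_{\theta,\theta}(x,x)]$. This vanishes because $R'$ is odd.
* Differentiating $\Phi$ gives the stated sum.

By Jensen's inequality, the partition functions have all positive and negative moments. The Malliavin derivatives of their logarithms have norm at most $\sqrt{R(0)t}$. These bounds justify the integration by parts and the use of Fubini's theorem. ∎

The kernel $K$ is antisymmetric. For $x>x'$, Lemma 2.1(1) gives
$$K(x,x')=Q\Big[\int_0^{\tau\wedge t}R'(D_s)\,ds\Big].\tag{5.1}$$
Thus $|K|\le\|R'\|_\infty A_{\ell_0}$, and Proposition 4.3 yields
$$\mathbb E|K(x,x')|^n\le C_n\sup_{s\le t}\mathbf P(D_s\le\ell_0)\le C_n.\tag{5.2}$$

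### 5.2 Spatial increments

Let $x>0$ and $U=L(x)-L(0)$. Lemma 5.1 gives
$$\mathbb EU^{2n}=(2n-1)\int_0^x\mathbb E\big[U^{2n-2}\big(K(y,x)-K(y,0)\big)\big]\,dy.\tag{5.3}$$
By Hölder's inequality and (5.2), the right side is at most $Cx\|U\|_{2n}^{2n-2}$. Hence, for all $t,x,x'$ and $p$,
$$\|L(t,x)-L(t,x')\|_p\le C_p|x-x'|^{1/2}.\tag{5.4}$$
Put $g_*(x)=-\int_0^xv$ with $v\sim\nu_0$. This process is the limit in law of $L(t,\cdot)-L(t,0)$, and (5.4) makes all moments converge. So $g_*$ is centered and satisfies the same bound. This is the first bound of Theorem C.

### 5.3 The height

Now let $U=L(0)-\mathbb EL(0)$ and $\sigma=\|U\|_{2n}<\infty$. By Lemma 5.1,
$$\mathbb E\big[U^{2n-1}(L(0)-L(x))\big]=-(2n-1)\int_0^x\mathbb E\big[U^{2n-2}K(y,0)\big]\,dy.$$
Spatial translations of white noise are mixing, so the left side tends to $\mathbb EU^{2n}$ as $x\to\infty$.

For paths started at $y\ge2\ell_0$ and $0$, the event $D_s\le\ell_0$ forces one of them to move by at least $y/4$. Hölder's inequality and (5.2) therefore give
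$$\sigma^2\le C\int_0^\infty\|K(y,0)\|_n\,dy\le C+C\int_0^\infty\sup_{s\le t}\mathbf P_0(|X_s|\ge y)^{1/n}\,dy.\tag{5.5}$$

The standard shear argument bounds the displacement in terms of $\sigma$. Apply (2.3) with $\theta=y/t$. It gives
$$Q_0(X_s\ge y)\le e^{-y^2/2t+\Delta},\qquad\|\Delta\|_{2n}\le2\sigma.$$
Split according to whether $\Delta>y^2/4t$, and treat $-X_s$ in the same way. Then
$$\mathbf P_0(|X_s|\ge y)\le2e^{-y^2/4t}+2\Big(\frac{8\sigma t}{y^2}\Big)^{2n}\le C\Big(\frac{(1+\sigma)t}{y^2}\Big)^{2n}.$$
Using this and the trivial bound $1$ in (5.5) gives $\sigma^2\le C+C\sqrt{(1+\sigma)t}$. Thus
$$\|L(t,0)-\mathbb EL(t,0)\|_p\le C_p(1+t)^{1/3}.\tag{5.6}$$
This is the second bound of Theorem C.

### 5.4 Diffusive initial data and the displacement

Call a continuous process $g$ *admissible* if it is independent of the noise, $g(0)=0$, and its increments satisfy the bounds (5.4) with the same constants. Admissibility is preserved by $g\mapsto g(z+\cdot)-g(z)$.

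**Lemma 5.2.** *Let $N=(1+t)^{1/3}$. Uniformly over admissible $g$ and $t,\lambda>0$,*
$$\|L^g(t,0)-\mathbb EL(t,0)\|_p\le C_pN,\qquad\mathbf P_0^g(|X_t|\ge\lambda N^2)\le C_p\lambda^{-p}.$$

*Proof.* The process $\hat g(y)=g(N^2y)/N$ is admissible. By Kolmogorov's criterion and scaling, $\|\sup_{|y|\le2^k}|\hat g(y)|\|_q\le C_q2^{k/2}$ for every $q$. Summing over dyadic annuli with $q>2p$ shows that $\Gamma=\sup_y(|\hat g(y)|-|y|)$ satisfies $\|\Gamma\|_p\le C_p$. By definition,
$$|g(y)|\le N\Gamma+|y|/N.$$
By (2.3) and (5.6), $\Lambda=\log Q_0[e^{2|X_t|/N}]$ satisfies $\|\Lambda\|_p\le C_pN$. Using Jensen's inequality for the lower bound,
$$|L^g(t,0)-L(t,0)|=\big|\log Q_0[e^{g(X_t)}]\big|\le N\Gamma+\Lambda.$$
With (5.6), this proves the first claim.

The same bounds give $\log Q_0^g[e^{|X_t|/N}]\le N\Gamma'$, where $\Gamma'=2\Gamma+2\Lambda/N$. Therefore
$$\mathbf P_0^g(|X_t|\ge\lambda N^2)\le\mathbb P(\Gamma'>\lambda/2)+e^{-\lambda/2}\le C_p\lambda^{-p}.\qquad∎$$

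The restriction of $Q_0$ to $[0,s]$ is a polymer of length $s$ with terminal function $L(t-s,\cdot)-L(t-s,0)$. This function is independent of the noise in the time interval $[t-s,t]$, and it is admissible by (5.4). Hence
$$\mathbf P_0\big(|X_s|\ge\lambda(1+s)^{2/3}\big)\le C_p\lambda^{-p}\qquad\text{uniformly in }t\ge s.\tag{5.7}$$
This proves the third bound of Theorem C.

## 6. Lower bounds in Theorem C

Assume (U) throughout this section.

### 6.1 Spatial increments

Consider polymers started at $x>0$ and $0$. By (5.1) and (U),
$$-\mathbb EK(x,0)=\mathbf E\int_0^{\tau\wedge t}|R'(D_s)|\,ds\ge0.$$

**Lemma 6.1.** *There are $c,x_0>0$ such that $\liminf_{t\to\infty}(-\mathbb EK(x,0))\ge c$ for every $x\ge x_0$.*

*Proof.* We first show that the paths meet with high probability. Translation invariance gives $\mathbf ED_s=x$, so Lemma 2.1(1) gives $\mathbf E[D_s;\tau>s]=x$. Thus
$$\mathbf P(\tau>s)\le x/\ell+\mathbf P(\tau>s,\ D_s\le\ell).$$
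Average over $s\in[0,t-3]$ and use Proposition 4.3:
$$\mathbf P(\tau>t-3)\le x/\ell+C_\ell/(t-3).$$
Since $\ell$ is arbitrary, this probability tends to zero.

By (5.7), $\mathbf P(\tau\le1)\le4\mathbf P_0(|X_1|\ge x/2)\le1/4$ for $x\ge x_0$, if $x_0$ is large. So the events $B_j=\{j+1<\tau\le j+2\}$, for integers $0\le j\le t-4$, have total probability at least $3/4-o(1)$.

Next we discard meetings that come from far away. Apply (4.2) with $I=[j,j+4]$, then Lemma 4.1(2), then (4.2) again:
$$\mathbf P(B_j,\ D_j>d_0)\le Ce^{-d_0^2/24}\,\mathbf P(j+3<\tau\le j+4).$$
Choose $d_0$, independently of $x$ and $t$, so that these terms sum to at most $1/4$.

In the same way, Lemma 4.1(3) gives
$$\mathbf E\int_j^{j+2}|R'(D_s)|\mathbf 1_{\{\tau>s\}}\,ds\ge c\,\mathbf P(B_j,\ D_j\le d_0).$$
Summing over $j$ yields $-2\,\mathbb EK(x,0)\ge c\,(1/2-o(1))$. ∎

Take $n=1$ in (5.3) and use antisymmetry and translation invariance. This gives
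$$\operatorname{Var}\big(L(x)-L(0)\big)=-2\int_0^x\mathbb EK(y,0)\,dy.$$
Let $t\to\infty$. Convergence of moments and Fatou's lemma give
$$\operatorname{Var}g_*(x)\ge cx\qquad(x\ge2x_0).\tag{6.1}$$

### 6.2 The height

We compare flat and stationary increments, in the manner of Cator and Pimentel [CP].

The variable $g_*(x)$ is centered, with variance at least $cx$ and fourth moment at most $Cx^2$. By Hölder's inequality, $\mathbb E(g_*(x))_+=\frac12\mathbb E|g_*(x)|\ge c\sqrt x$. By Paley–Zygmund, there is $\kappa>0$ such that
$$\mathbb P\big(g_*(x)\ge2\kappa\sqrt x\big)\ge2\kappa\qquad(x\ge2x_0).\tag{6.2}$$

Let $t\ge1$ and $N=(1+t)^{1/3}$. For $\lambda\ge2$ and $\delta\in(0,1]$, set
$$x=\delta N^2,\qquad z=\lambda N^2,\qquad\theta=2z/t.$$
By Lemma 5.2 and shear, $\mathbf P_x^{g_*}(X_t\ge z)$ and $\mathbf P_0^\theta(X_t\le z)$ are both at most $C/\lambda$. Fix $\lambda$ so large that, with probability at least $1-\kappa$, both quenched probabilities are at most $1/2$. On that event, Lemma 2.1(2) gives
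$$L^{g_*}(x)-L^{g_*}(0)\le L_\theta(x)-L_\theta(0)+\log4.$$
The left side has the law of $g_*(x)$, because $\nu_0$ is invariant. By (2.2) and (6.2), for large $t$,
$$\mathbb P\big(L(x)-L(0)\ge2\kappa\sqrt\delta\,N-\theta x-\log4\big)\ge\kappa.$$
Here $\theta x\le4\lambda\delta N$. Fix $\delta$ with $4\lambda\sqrt\delta\le\kappa/2$. For large $t$ the threshold is at least $\kappa\sqrt\delta\,N$, so
$$4\operatorname{Var}L(t,0)\ge\mathbb E\big(L(x)-L(0)\big)^2\ge\kappa^3\delta\,t^{2/3}.\tag{6.3}$$

### 6.3 The displacement

By (5.5) with $n=1$ and Chebyshev's inequality,
$$\operatorname{Var}L(t,0)\le C+C\sup_{s\le t}\|X_s\|_2.$$
Together with (6.3), this completes the proof of Theorem C. ∎

## 7. Proof of Theorem B

We first show that the two sides of the shock are almost uncorrelated.

**Lemma 7.1.** *The covariance $\Sigma_t(x)=\operatorname{Cov}(L_a(t,x),L_{-a}(t,0))$ is bounded uniformly in $t>0$ and $x\ge0$.*

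*Proof.* By Lemma 5.1, $\Sigma_t'(x)=\mathbb EK_{a,-a}(x,0)$. By mixing, $\Sigma_t(x)\to0$ as $x\to\infty$.

For the two paths in $K_{a,-a}(x,0)$, both $X_s-x-as$ and $X_s'+as$ have the annealed law appearing in (5.7). If $|X_s-X_s'|\le\ell_0$, one of them has absolute value at least $(x+2as-\ell_0)/2$. By (5.7) with $p=9$, this has probability at most $C(1+x+s)^{-3}$. Hence
$$|\Sigma_t(x)|\le C\int_0^\infty\!\!\int_0^\infty(1+y+s)^{-3}\,ds\,dy<\infty.\qquad∎$$

### Case (F)

By (2.1), $Y_t(x)-2ax$ is stationary in $x$. Thus
$$\mathbb P(b_t>x)=\mathbb P(Y_t(x)<0)=\mathbb P(Y_t(0)<-2ax),$$
which means that
$$b_t\overset{\rm law}=\frac{L_{-a}(t,0)-L_a(t,0)}{2a}.$$
By (2.2), each $L_{\pm a}(t,0)$ has the law of $a^2t/2+L(t,0)$. So $\mathbb Eb_t=0$, and (5.6) gives the moment bounds. Lemma 7.1 gives
$$\operatorname{Var}b_t=\frac{\operatorname{Var}h(t,0)}{2a^2}+O(1).$$
The lower bound now follows from (6.3).

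### Case (S)

In this subsection $\mathbb E$ refers to the untilted initial law $\nu_{-a,a}$, while $\hat{\mathbb E}$ and $\hat{\mathbb P}$ refer to $\hat\nu$.

**Step 1: removing the tilt.** Let $b_t^y=Y_t^{-1}(Y_0(y))$ be the shock started at $y$. Under the untilted law, the distribution of $(b_t^y-y,\ Y_0'(y))$ does not depend on $y$. The density of the tilt is $Y_0'(0)/2a$.

The substitution $\zeta=Y_0(y)$ gives
$$(-Y_t(x))_+=\int_{-\infty}^0\mathbf 1_{\{b_t^y>x\}}\,Y_0'(y)\,dy.$$
The expectation of the right side is $2a\int_{-\infty}^0\hat{\mathbb P}(b_t>x-y)\,dy$. This, and the same argument on $y>0$, give
$$2a\,\hat{\mathbb E}(b_t-x)_+=\mathbb E(-Y_t(x))_+,\qquad2a\,\hat{\mathbb E}(x-b_t)_+=\mathbb E(Y_t(x))_+.\tag{7.1}$$

**Step 2: reduction to the initial data.** Put $g_+(y)=f_B(y)-ay$ and $g_-(y)=f_T(y)+ay$. Each has the law of $g_*$. By (2.2),
$$L^{f_B}(t,x)=ax+\tfrac12a^2t+g_+(x+at)+\Xi_+,$$
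$$L^{f_T}(t,x)=-ax+\tfrac12a^2t+g_-(x-at)+\Xi_-,$$
where each $\Xi_\pm$ has the law of $L^{g_*}(t,0)$. Subtracting,
$$Y_t(x)=2ax+g_+(x+at)-g_-(x-at)+\Xi.\tag{7.2}$$
Here $\Xi=\Xi_+-\Xi_-$ is centered, and Lemma 5.2 gives $\|\Xi\|_q\le C_qt^{1/3}$ for $t\ge1$. In particular $\mathbb EY_t(0)=0$, so (7.1) gives $\hat{\mathbb E}b_t=0$.

**Step 3: upper bound.** By (7.2), $\|Y_t(x)-2ax\|_q\le C_q(t+|x|)^{1/2}$. For $x>0$, (7.1) yields
$$\hat{\mathbb P}(b_t>2x)\le\frac{\mathbb E(-Y_t(x))_+}{2ax}\le\frac{\mathbb E|Y_t(x)-2ax|^q}{(2ax)^q}\le C_q\Big(\frac{t+x}{x^2}\Big)^{q/2}.$$
For $x=\lambda\sqrt t$ with $\lambda,t\ge1$, this is at most $C_q\lambda^{-q/2}$. The left tail is treated identically. As $q$ is arbitrary, all the moment bounds follow.

**Step 4: lower bound.** The pair $(f_B,f_T)$ is the limit in law of $\big(L_{a}(t,\cdot)-L_{a}(t,0),\ L_{-a}(t,\cdot)-L_{-a}(t,0)\big)$. Moments converge by (5.4) and (2.2). So, for $x\ge0$,
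$$\operatorname{Cov}\big(g_+(x),g_-(-x)\big)=\lim_{t\to\infty}\big[\Sigma_t(2x)-2\Sigma_t(x)+\Sigma_t(0)\big].$$
By Lemma 7.1, this is bounded uniformly in $x$.

Under (U), (6.1) now shows that $g_+(at)-g_-(-at)$ has variance at least $ct$ for large $t$. Its fourth moment is at most $Ct^2$, so its first absolute moment is at least $c\sqrt t$. By (7.1) and (7.2),
$$2a\,\hat{\mathbb E}|b_t|=\mathbb E|Y_t(0)|\ge c\sqrt t-Ct^{1/3}.$$
Since $\hat{\mathbb E}b_t=0$, the variance of $b_t$ is at least $ct$ for large $t$. ∎

## References

* [BC] L. Bertini, N. Cancrini, *The stochastic heat equation: Feynman–Kac formula and intermittence*, J. Stat. Phys. 78 (1995).
* [BQS] M. Balázs, J. Quastel, T. Seppäläinen, *Fluctuation exponent of the KPZ/stochastic Burgers equation*, J. Amer. Math. Soc. 24 (2011).
* [BTV] S. Bezerra, S. Tindel, F. Viens, *Superdiffusivity for a Brownian polymer in a continuous Gaussian environment*, arXiv:0810.4378.
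* [CP] E. Cator, L. Pimentel, *On the local fluctuations of last-passage percolation models*, Stochastic Process. Appl. 125 (2015).
* [DGR] A. Dunlap, C. Graham, L. Ryzhik, *Stationary solutions to the stochastic Burgers equation on the line*, arXiv:1910.07464. Results are numbered as cited in [DR].
* [DR] A. Dunlap, L. Ryzhik, *Viscous shock solutions to the stochastic Burgers equation*, arXiv:2009.04369.
* [DS] A. Dunlap, E. Sorensen, *Viscous shock fluctuations in KPZ*, arXiv:2406.06502.
* [FS] H. Freistühler, D. Serre, *$L^1$ stability of shock waves in scalar viscous conservation laws*, Comm. Pure Appl. Math. 51 (1998).
* [GQ] Y. Gu, J. Quastel, *Integration by parts and invariant measure for KPZ*, 2024.
* [GQX] Y. Gu, J. Quastel, T. Xian, *Height function covariance and point-to-line coalescence in the directed landscape*, arXiv:2611.33444.
* [KM] S. Karlin, J. McGregor, *Coincidence probabilities*, Pacific J. Math. 9 (1959).
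* [La] H. Lacoin, *Influence of spatial correlation for directed polymers*, arXiv:0912.3732.
* [Me] O. Mejane, *Upper bound of a volume exponent for directed polymers in a random environment*, Ann. Inst. H. Poincaré Probab. Statist. 40 (2004).
* [RSZZ] F. Rassoul-Agha, X. Shen, R. Zhang, G. Zheng, *Coalescence and fluctuations of O'Connell–Yor polymers via the free-energy correlation profile*, arXiv:2609.02064.
* [RT] C. Rovira, S. Tindel, *On the Brownian directed polymer in a Gaussian random environment*, arXiv:math/0409135.
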